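\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage{natbib}
\usepackage[margin=1.1in]{geometry}

\title{The bias and limit law of isotonic estimators\\ of a bivariate distribution function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Fh}{\widehat{F}}
\newcommand{\Ft}{\widetilde{F}}
\newcommand{\gt}{\widetilde{g}}
\newcommand{\eps}{\varepsilon_n}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|{#1}\|}
\newcommand{\vnorm}[1]{\|{#1}\|_{\mathrm{v}}}

\begin{document}
\maketitle

\begin{abstract}
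We study two extensions of isotonic regression to the estimation of a bivariate distribution function: entirely monotone least squares, and the nonparametric maximum likelihood estimator (MLE) for bivariate current status data. Their limit distributions have been unknown, and the MLE has been conjectured to keep the univariate pointwise rate $n^{-1/3}$. For a distribution with a continuous positive density, we prove that both estimators have error of exact order $n^{-1/3}\sqrt{\log n}$, that their bias is negligible on this scale, and that they are asymptotically normal. The variance is explicit up to one universal constant. The normal approximation holds at all points outside a set of vanishing area, and it shows that the conjectured rate fails at almost every point.
\end{abstract}

\section{Introduction}

Isotonic regression with values in $[0,1]$ fits a distribution function to noisy observations of its values. We consider the same problem in two dimensions. Let $\cF$ be the class of distribution functions on $\R^2$, let $F_0\in\cF$ be unknown, and let $X_1,\dots,X_n$ be independent design points in $[0,1]^2$ with density $q$.

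In the \emph{regression model} we observe $Y_i=F_0(X_i)+Z_i$ and compute
\begin{equation}\label{eqn:lse}
\Fh\in\arg\min_{F\in\cF}\sum_{i=1}^n\big(Y_i-F(X_i)\big)^2 .
\end{equation}
This is the entirely monotone regression of \citet{fang2021}, with values restricted to $[0,1]$. Any other known range can be handled by rescaling.

In the \emph{bivariate current status model} there are unobserved event times $T_i=(T_{i1},T_{i2})\sim F_0$, independent of the design. We learn only whether $T_{i1}\le X_{i1}$ and whether $T_{i2}\le X_{i2}$. For $c\in\{11,10,01,00\}$, let $\Delta_{i,c}$ indicate that these two indicators take the values $c$. If $F$ has marginals $F^{(1)},F^{(2)}$, the four outcomes have probabilities
\[
p^F_{11}=F,\qquad p^F_{10}=F^{(1)}-F,\qquad p^F_{01}=F^{(2)}-F,\qquad p^F_{00}=1-F^{(1)}-F^{(2)}+F,
\]
and the MLE is
\begin{equation}\label{eqn:mle}
\Fh\in\arg\max_{F\in\cF}\sum_{i=1}^n\sum_c\Delta_{i,c}\log p^F_c(X_i).
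\end{equation}
The univariate version of~\eqref{eqn:mle} is the isotonic regression of binary data \citep{groeneboom1992}. The bivariate version is the basic nonparametric estimator for a pair of interval censored event times. For its computation and for alternatives to it, see \citet{song2001,maathuis2005,wu2012,groeneboom2013}. In this paper we determine the asymptotic risk and distribution of both estimators, and show that their bias is of smaller order than their error.

\subsection{Bias and variance}

In one dimension, the error of isotonic regression at a point of positive slope has order $n^{-1/3}$, and its limit law is Chernoff's distribution \citep{groeneboom1992}. The bias is much smaller. \citet{banerjee2019} use this fact to show that averaging over subsamples lowers the risk. \citet{dai2020} prove that for smooth, strictly increasing signals the bias is at most $n^{-2/3}$ up to logarithms, and they ask what happens in higher dimensions.

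The published results for the bivariate estimators are bounds on global losses. With a lattice design and Gaussian noise, \citet{fang2021} bound the risk of entirely monotone least squares by a multiple of $n^{-2/3}\log n$. Their minimax lower bounds show that a logarithmic factor is needed in the worst case. Such bounds use signals that change with $n$, so they say nothing about a fixed smooth $F_0$. For the MLE, \citet{gao2013} bound the Hellinger error by $O_P(n^{-1/3}\log n)$.

The local behavior has remained open. \citet{song2001} gives a pointwise minimax lower bound of order $n^{-1/3}$ in the current status model. \citet{groeneboom2013} constructs other estimators that converge at this rate under smoothness conditions. He also records, and questions, the conjecture that the MLE does so. To our knowledge, no limit distribution has been obtained for either~\eqref{eqn:lse} or~\eqref{eqn:mle}.

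\subsection{Contributions}

Let $f_0$ be the density of $F_0$. Let $\sigma^2(x)$ be the noise variance in the regression model, and let $\sigma^2(x)=\big(\sum_c1/p^{F_0}_c(x)\big)^{-1}$ in the current status model. We prove that in both models
\begin{equation}\label{eqn:summary}
\frac{n^{1/3}}{\sqrt{\log n}}\big(\Fh(x)-F_0(x)\big)\ \approx\ \mathcal N\left(0,\ \kappa\left(\frac{\sigma^2(x)f_0(x)}{q(x)}\right)^{2/3}\right),
\end{equation}
where $\kappa\in(0,\infty)$ is universal. The approximation holds in distribution for all $x$ outside a set whose area tends to zero. We do not prove it at a prescribed point. We also show that the integrated risk is asymptotically what~\eqref{eqn:summary} predicts, and that the bias contributes a vanishing share of it. It follows that the $n^{-1/3}$ conjecture is false, and that sample splitting gives confidence intervals that need no estimate of $f_0$.

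The reason for the change from one dimension is as follows. A univariate fit responds to the noise in an interval of length $n^{-1/3}$ around $x$. A bivariate fit responds to the noise in every rectangle of area $n^{-1/3}$ around $x$, and these rectangles have order $\log n$ essentially different aspect ratios. We show that the responses at different aspect ratios add up like the increments of a martingale.

To prove this we build a near-optimal fit as a Riesz product over aspect ratios. Riesz products of Haar functions come from discrepancy theory and the planar small ball problem \citep{halasz1981,talagrand1994,temlyakov1995}. See \citet{bilyk2017} for their relation to nets, and \citet{blei2007} for the related entropy of distribution functions. Normal limits for discrepancy functions at a random point are also known \citep{drmota2005}. Our products are driven by the noise, and the main new step is to show that they attain the optimal value of the criterion, including its leading constant. Concavity of the criterion then forces the estimator to be close to such a product.

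\section{Main results}

We write
\[
\eps=n^{-1/3}\sqrt{\log n},
\]
and $\norm{\cdot}$ denotes the norm of $L^2([0,1]^2)$. The observations are i.i.d., and their distribution does not depend on $n$. In both models we assume that
\begin{equation}\label{eqn:assump}
\begin{gathered}
\text{$F_0$ has continuous marginals and has a density $f_0$ on $[0,1]^2$,}\\
\text{and $f_0$ and $q$ are continuous and strictly positive on $[0,1]^2$.}
\end{gathered}
\end{equation}
The distribution may have mass outside the square. In the regression model we allow heteroscedastic subexponential noise: for some $\lambda>0$,
\begin{equation}\label{eqn:noise}
\begin{gathered}
\E[Z\mid X]=0,\qquad \E\big[e^{|Z|/\lambda}\mid X\big]\le2,\\
\text{and $\sigma^2(x)=\E[Z^2\mid X=x]$ is continuous and positive on $(0,1)^2$.}
\end{gathered}
\end{equation}
In the current status model the probabilities $p^0_c=p^{F_0}_c$ may vanish on the boundary. We assume that for some constant $A$, all $c$, and all $x\in(0,1)^2$,
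\begin{equation}\label{eqn:doubling}
p^0_c(x')\le A\,p^0_c(x)\quad\text{whenever }|x'_j-x_j|\le\tfrac12\min\{x_j,1-x_j\}\text{ for }j=1,2.
\end{equation}
This follows from~\eqref{eqn:assump} if $F_0$ is concentrated on the square, and also if all four probabilities are positive on the closed square.

The estimators need not be unique, and our results hold for every measurable choice. In what follows, $\Fh$ is either the estimator~\eqref{eqn:lse} under~\eqref{eqn:assump} and~\eqref{eqn:noise}, or the estimator~\eqref{eqn:mle} under~\eqref{eqn:assump} and~\eqref{eqn:doubling}.

\subsection{Exact risk and negligible bias}

\begin{theorem}\label{thm:risk}
There is a universal constant $\kappa\in(0,\infty)$ such that, with
\[
s(x)=\sqrt\kappa\left(\frac{\sigma^2(x)f_0(x)}{q(x)}\right)^{1/3},
\]
we have
\[
\eps^{-2}\norm{\Fh-F_0}^2\to\norm{s}^2\quad\text{in }L^1(\PP),\qquad\text{and}\qquad \eps^{-1}\norm{\E\Fh-F_0}\to0 .
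\]
\end{theorem}

Thus the logarithm in the worst-case risk is present at every $F_0$ that satisfies our assumptions, including the uniform distribution. It comes entirely from the variance. For the MLE, the proof also shows that the Hellinger error has exact order $\eps$; see~\eqref{eqn:moments}.

\subsection{Asymptotic normality}

Let $\Phi$ be the standard normal distribution function.

\begin{theorem}\label{thm:clt}
With $s$ as in Theorem~\ref{thm:risk},
\[
\int_{[0,1]^2}\sup_{z\in\R}\left|\PP\left\{\frac{\Fh(x)-F_0(x)}{\eps\,s(x)}\le z\right\}-\Phi(z)\right|dx\to0 .
\]
\end{theorem}

Along a subsequence the integrand tends to zero almost everywhere. This disproves the conjectured rate.

\begin{corollary}
For almost every $x\in(0,1)^2$, the sequence $n^{1/3}\big(\Fh(x)-F_0(x)\big)$ is not bounded in probability.
\end{corollary}

The absence of bias also makes sample splitting effective.

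\begin{corollary}\label{cor:split}
Fix $m\ge2$ and a level $1-\beta\in(0,1)$. Compute the estimator on $m$ disjoint subsamples of size $\lfloor n/m\rfloor$. Let $F_{\rm av}(x)$ and $\mathrm{sd}(x)$ be the sample mean and sample standard deviation of the $m$ fits at $x$. Then
\[
\frac{\E\norm{F_{\rm av}-F_0}^2}{\E\norm{\Fh-F_0}^2}\to m^{-1/3}.
\]
Moreover, the probability that the Student interval $F_{\rm av}(x)\pm t_{m-1,1-\beta/2}\,\mathrm{sd}(x)/\sqrt m$ contains $F_0(x)$ converges to $1-\beta$ in $L^1(dx)$.
\end{corollary}

The first claim follows from Theorem~\ref{thm:risk} by splitting the risk into squared bias and variance. The second follows from Theorem~\ref{thm:clt} and the continuous mapping theorem, applied along subsequences on which the convergence holds almost everywhere.

\subsection{A formula for the constant}

Let $W$ be white noise on the unit square, so that $W(g)\sim\mathcal N(0,\norm g^2)$. For an integer $M\ge2$, let $H_M$ be the space of functions that are constant on the cells of the uniform $M\times M$ grid and integrate to zero along every horizontal and vertical line. Let $\Pi_M$ be the orthogonal projection onto $H_M$.

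A \emph{rule of size $M$} is a random element $\alpha$ of $H_M$ that is a measurable function of $\Pi_MW$ and satisfies
\[
\alpha\ge-1,\qquad \E\alpha=0 .
\]
In other words, $1+\alpha$ is a copula density that is chosen after seeing the noise and is uniform on average. Write $\gamma(x)=\int_{[0,x]}\alpha$, where $[0,x]=[0,x_1]\times[0,x_2]$. Define
\begin{equation}\label{eqn:SN}
S(\alpha)=\sqrt M\,\E W(\gamma),\qquad
N(\alpha)=M^2\,\E\norm\gamma^2+\frac{\E\norm{\partial_1\gamma}^2\;\E\norm{\partial_2\gamma}^2}{1-\rho},
\end{equation}
where $\rho=M^{-2}\E\norm{1+\alpha}^2$. Since $1+\alpha$ has uniform marginals, we have $1+\alpha\le M$ and $|\partial_j\gamma|\le1$. Hence $\rho\le1/M$, and the last term in~\eqref{eqn:SN} is at most $2$.

\begin{theorem}\label{thm:kappa}
The constant in Theorems~\ref{thm:risk} and~\ref{thm:clt} is
\begin{equation}\label{eqn:kappa}
\kappa=\sup_\alpha\kappa(\alpha),\qquad \kappa(\alpha)=\frac1{3\log M}\left(\frac{S(\alpha)^4}{16N(\alpha)}\right)^{1/3},
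\end{equation}
where the supremum is over all $M\ge2$ and all rules of size $M$ with $S(\alpha)>0$.
\end{theorem}

\section{Proofs of main results}

From now on $\kappa$ is defined by~\eqref{eqn:kappa}, and we prove the three theorems together. Positive constants $C,c_0$ may change from line to line.

\subsection{Properties of distribution functions}

For a rectangle $R$ we write $|R|$ for its area and $g[R]$ for the alternating sum of the values of $g$ at its corners. Thus $F[R]$ is the mass that $F$ gives to the half-open rectangle. We write $g^R$ for the restriction of $g$ to $R$, rescaled to the unit square.

If $g(x)=\mu([0,x])$ for a finite signed measure $\mu$ on $[0,1]^2$, let $\vnorm g=|\mu|([0,1]^2)$. This norm dominates the supremum norm. Since $g$ is an integral of quadrant indicators, linear operations can be bounded on those indicators. In this way one sees that averaging over the cells of a grid does not increase $\vnorm g$, and that a cyclic translation increases it by a factor of at most $9$. Similarly,
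\begin{equation}\label{eqn:variation}
\vnorm{(p^F_c)^R}\le4\max_Rp^F_c
\end{equation}
for every closed rectangle $R$.

We use the tensor Haar basis, in which each factor is either the constant $1$ or the $\pm1$ valued Haar function of a dyadic interval. A basis function has \emph{level} $j$ if its support has area $2^{-j}$. We define $W(g)$ by the Haar series of $g$. The proof of the next lemma shows that this version of $W$ is linear, and is $L^2$-continuous on sets where $\vnorm g$ is bounded.

\begin{lemma}\label{lem:multiplier}
Let $\Z$ and $K$ be given by one of the following.
\begin{itemize}
\item[(i)] $\Z=W$, and $K\ge2$ is arbitrary.
\item[(ii)] $\Z(g)=\nu^{-1/2}\sum_{i=1}^n\xi_ig(X_i)$ and $K=\nu^{1/3}\ge2$. Here the pairs $(X_i,\xi_i)$ are i.i.d., $\E[\xi\mid X]=0$, and $n\E\big[|\xi|^j\one_B(X)\big]\le j!\,b^j\nu|B|$ for all integers $j\ge1$ and Borel sets $B\subseteq[0,1]^2$.
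\end{itemize}
There is a random variable $\Xi$, with $\E\Xi^p$ bounded in terms of $p$ and $b$ alone, such that for all $g$,
\begin{align}
|\Z(g)|&\le\Xi\Big(\sqrt{K\log K}\,\norm g+K^{-1/2}(\log K)\vnorm g\Big),\label{eqn:mult}\\
|\Z(g)|&\le\Xi\Big(\sqrt K\,\norm g+K^{-1/2}\vnorm g\Big)\quad\text{if $g$ depends on one coordinate},\label{eqn:mult1}\\
|\Z(g-Pg)|&\le\Xi\,K^{-9/16}(\log K)^3\vnorm g.\label{eqn:tail}
\end{align}
In~\eqref{eqn:tail}, $P$ is the projection onto the levels $j$ with $2^j\le K^{9/8}$.
\end{lemma}

The proof is a standard thresholding argument, given in Appendix~\ref{app:multiplier}. To apply case (ii) on a smaller rectangle, we set $\xi_i=0$ for the points outside it and rescale.

\subsection{Product lemma}

We first apply one rule at many aspect ratios at once. Fix a rule $\alpha$ of size $M$, with $S=S(\alpha)>0$ and $N=N(\alpha)$, and fix an integer $k\ge1$. For $l=1,\dots,k$, the $l$th \emph{layer} is the tiling of the unit square by rectangles of width $M^{-(l-1)}$ and height $M^{-(k-l)}$.

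On each tile $R$, rescale $W$ to a standard white noise on the unit square and apply the rule, obtaining $\alpha_R$ and $\gamma_R$. Let $\psi_l$ be the function with $\psi_l^R=\alpha_R$ on each tile of layer $l$. Define
\[
\Gamma_k(x)=\int_{[0,x]}\left(\prod_{l=1}^k(1+\psi_l)-1\right).
\]

\begin{lemma}[Product lemma]\label{lem:product}
The random function $\Gamma_k$ has the following properties.
\begin{itemize}
\item[(a)] It vanishes on the boundary of the square. Also $\partial_1\partial_2\Gamma_k\ge-1$, $\vnorm{\Gamma_k}\le2$, and $\E\Gamma_k=0$.
\item[(b)] $\E W(\Gamma_k)=kSM^{-k/2}$.
\item[(c)] Let $V_k=M^k\Gamma_k/\sqrt{kN}$. The variables $\norm{V_k}^2$ are uniformly integrable, and $\E\norm{V_k}^2\to1$ as $k\to\infty$.
\item[(d)] For each $\theta\in\R$, $\E e^{i\theta V_k(x)}\to e^{-\theta^2/2}$ in $L^2(dx)$.
\end{itemize}
\end{lemma}

\begin{proof}
Each $\alpha_R$ depends on the projection of $W$ onto a copy of $H_M$ supported on $R$. These copies are mutually orthogonal. Within a layer their supports are disjoint. If $l<l'$, a function from layer $l$ is constant in $x_1$ on grid intervals of length $M^{-(l'-1)}$, whereas a function from layer $l'$ integrates to zero over each such interval. Hence the $\alpha_R$ are i.i.d.

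Expanding the product according to the first and last factors used gives
\[
\prod_l(1+\psi_l)-1=\sum_l\psi_l+\sum_{l<l'}\psi_l\,\psi_{l'}\prod_{l<j<l'}(1+\psi_j).
\]
Consider a cell of the grid with width $M^{-(l'-1)}$ and height $M^{-(k-l)}$. On this cell, $\psi_l$ is a function of $x_2$ with integral zero, $\psi_{l'}$ is a function of $x_1$ with integral zero, and each $\psi_j$ with $l<j<l'$ is constant. When we integrate the $(l,l')$ term over $[0,x]$, only the cell containing $x$ can therefore contribute. The same is true of $\psi_l$ and its own tiles.

Let $\alpha_l,\gamma_l$ belong to the tile of layer $l$ that contains $x$, and let $z_l\in[0,1]^2$ be the relative position of $x$ in that tile. Carrying out the integrals, we find
\begin{equation}\label{eqn:expansion}
M^k\Gamma_k(x)=\sum_{l'=1}^k\left[M\gamma_{l'}(z_{l'})+\partial_2\gamma_{l'}(z_{l'})\sum_{1\le l<l'}\partial_1\gamma_l(z_l)\prod_{l<j<l'}\frac{1+\alpha_j(z_j)}M\right]
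\end{equation}
away from the grid lines. Each term of the expansion integrates to zero along every horizontal and vertical line, so $\Gamma_k$ vanishes on the boundary. The product $\prod_l(1+\psi_l)$ is thus a probability density, and its expectation is $1$ by independence. This proves (a).

Each $(l,l')$ term in~\eqref{eqn:expansion} is a product of functions of orthogonal components of $W$, and two of its factors are centered. It is therefore uncorrelated with every $W(g)$. Only the terms $M\gamma_l$ contribute to $\E W(\Gamma_k)$. A tile $R$ contributes $|R|^{3/2}SM^{-1/2}$, and there are $kM^{k-1}$ tiles, each of area $M^{1-k}$. This proves (b).

Now let $x=U$ be uniform and independent of $W$. Take i.i.d.\ uniform digits $a_l,b_l\in\{0,\dots,M-1\}$ for $l\in\mathbb Z$, and write $U=(0.a_1a_2\ldots,\ 0.b_kb_{k-1}\ldots)$ in base $M$. Then
\[
z_l=(0.a_la_{l+1}\ldots,\ 0.b_lb_{l-1}\ldots).
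\]
The rules $\alpha_1,\dots,\alpha_k$ are i.i.d.\ and independent of the digits. Extend them to an i.i.d.\ sequence indexed by $\mathbb Z$, and let $D_{l'}$ be the bracket in~\eqref{eqn:expansion} with the inner sum taken over all integers $l<l'$.

The factor $\partial_1\gamma_l(z_l)$ depends only on $\alpha_l$, $a_l$ and $(b_j)_{j\le l}$. The factor $\partial_2\gamma_{l'}(z_{l'})$ depends only on $\alpha_{l'}$, $b_{l'}$ and $(a_j)_{j\ge l'}$. Each intermediate factor depends only on $\alpha_j,a_j,b_j$. These factors are independent, so the $(l,l')$ term has second moment
\[
\E\norm{\partial_1\gamma}^2\;\E\norm{\partial_2\gamma}^2\;\rho^{\,l'-l-1}.
\]
Distinct terms are orthogonal, because the first and last factors of each are centered given the digits. Consequently $\E D_0^2=N$, and
\[
\E\Big(M^k\Gamma_k(U)-\sum_{l=1}^kD_l\Big)^2\le\sum_{l\le0<l'}\rho^{\,l'-l-1}\le4 .
\]

The sequence $(D_l)$ is stationary and ergodic, since it is a function of the shifts of an i.i.d.\ sequence. It is a martingale difference sequence for the filtration generated by all the digits and by $(\alpha_j)_{j\le l}$. The central limit theorem for such sequences \citep{billingsley1961} gives $V_k(U)\Rightarrow\mathcal N(0,1)$. We also have $\E V_k(U)^2\to1$. Hence the variables $V_k(U)^2$ are uniformly integrable, and so are their conditional expectations $\norm{V_k}^2$. This proves (c).

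Finally, let $V'_k$ and $D'_l$ be built from an independent noise and the same digits. The same theorem applied to $D_l-D'_l$ gives $V_k(U)-V'_k(U)\Rightarrow\mathcal N(0,2)$. With $\phi_k(x)=\E e^{i\theta V_k(x)}$, we conclude that $\int\phi_k\to e^{-\theta^2/2}$ and $\int|\phi_k|^2\to e^{-\theta^2}$. This proves (d).
\end{proof}

We can now check that $0<\kappa<\infty$. For positivity take $M=3$. Let $v$ be the step function with values $1,0,-1$ and let $\Lambda$ be its primitive. The cell averages of $\Lambda$ are $\frac16,\frac13,\frac16$, so $\Pi_3(\Lambda\otimes\Lambda)\ne0$. The rule $\alpha=\mathrm{sign}\big(W(\Pi_3(\Lambda\otimes\Lambda))\big)\,v\otimes v$ therefore has $S(\alpha)>0$.

For finiteness, apply~\eqref{eqn:mult} to $\Gamma_k$ with $K=M^k/t$, take expectations, and let $k\to\infty$. This gives
\[
S\le C\Big(\sqrt{N(\log M)/t}+\sqrt t\,\log M\Big)\quad\text{for all }t>0.
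\]
The choice $t=\sqrt{N/\log M}$ yields $S^4/N\le C(\log M)^3$.

\subsection{Debiasing lemma}

A rule is unbiased, and its primitive vanishes on the boundary. An optimal fit need have neither property. The next lemma shows that this extra freedom has no effect on the leading term of the optimal value.

For $V\ge2$ and $\delta\in(0,1)$, define
\[
\mathcal G(V,\delta)=\Big\{g:\ \vnorm g\le V,\quad g[R]\ge-|R|\text{ for all rectangles }R,\quad g\big[[0,1]^2\big]\le\delta\Big\}.
\]

\begin{lemma}[Debiasing lemma]\label{lem:debias}
For fixed $V$ and $\delta$, as $K\to\infty$,
\[
\E\sup_{g\in\mathcal G(V,\delta)}\Big\{K^{-3/2}W(g)-\tfrac12\norm g^2\Big\}\le\Big(\tfrac92\kappa(1+2\delta)^{2/3}+o(1)\Big)\frac{\log K}{K^2}.
\]
\end{lemma}

We remove the bias by a random cyclic translation. We then move the noise slightly, so that it becomes independent of the boundary values, and average those values out. The tool for moving the noise is the inequality of \citet{talagrand1996}: a law on $\R^d$ with relative entropy $H$ with respect to the standard Gaussian can be coupled to that Gaussian with expected squared distance at most $2H$. Paying for a conditioning by a transport inequality is an idea of \citet{marton1986}.

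\begin{proof}
Set $L=\log K$, $M=\lceil KL^{-1/4}\rceil$ and $b=1+2\delta$. Constants in this proof may depend on $V$. By separability and monotone convergence, it suffices to prove the bound uniformly over finite subsets of $\mathcal G(V,\delta)$ that contain $0$. Let $g$ be a maximizer over such a subset. Its criterion value is nonnegative, so~\eqref{eqn:mult} gives
\begin{equation}\label{eqn:apriori}
\E\norm g^2\le CL/K^2 .
\end{equation}

\emph{Translation.} Let $h$ be uniform on $\{0,\frac1M,\dots,\frac{M-1}M\}^2$ and independent of $W$. Write $\tau\phi(x)=\phi(x+h\bmod1)$, and define
\[
\check W(\phi)=W(\tau^{-1}\phi),\qquad \check g=\tau(g-\E g).
\]
Then $\check W$ is a white noise, $\E\check g=0$, $\E\check W(\check g)=\E W(g)$, and $\E\norm{\check g}^2\le\E\norm g^2$.

Let $d$ be the step function equal to $M^2g[R]$ on each cell $R$ of the $M\times M$ grid. Then $\tau d\ge-1$, and $\E\tau d$ is a constant $\bar d\le\delta$. Put $u(x)=\int_{[0,x]}\tau d$.

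Call a grid node \emph{marked} if it lies on one of the lines $x_1\in\{0,h_1,1\}$ or $x_2\in\{0,h_2,1\}$. In one dimension, the total increment of $\phi$ along the cyclic interval from $h$ to $h+x$ is
\[
\phi(x+h\bmod1)-\phi(h)+\one\{x+h\ge1\}\big(\phi(1)-\phi(0)\big).
\]
Apply this in both coordinates. At each node $x$, it shows that $u(x)-\tau g(x)$ is a signed sum of at most $15$ values of $g$ at marked nodes, with signs and nodes determined by $x$ and $h$. If $x_1=1$ or $x_2=1$, then $\tau g(x)$ is itself a value at a marked node.

Let $\mu$ be the signed measure of $g$. For $x$ in a grid cell, let $\omega(x)$ be the $|\mu|$-mass of the row of that cell plus the $|\mu|$-mass of its column. Here rows and columns are based on the intervals $(\frac jM,\frac{j+1}M]$. If $\underline x$ is the lower left node of the cell, then
\begin{equation}\label{eqn:omega}
|g(x)-g(\underline x)|\le\omega(x),\qquad \int\omega\le2V/M .
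\end{equation}

\emph{Moving the noise.} Let $\Theta$ record $h$, together with the values of $g$ at the marked nodes and the $2M$ row and column masses, all rounded to multiples of $M^{-3}$. It takes at most $e^{CM\log M}$ values.

Fix a finite-dimensional subspace of $L^2$ that contains all possible values of $\check g$, all step functions on the grid, and their primitives. On this subspace $\check W$ is a standard Gaussian vector. Its conditional law given $\Theta=\theta$ has relative entropy at most $-\log\PP\{\Theta=\theta\}$. Applying Talagrand's inequality for each $\theta$, we obtain a standard Gaussian vector $W'$ such that
\begin{equation}\label{eqn:transport}
W'\text{ is independent of }\Theta,\qquad \E|W'-\check W|^2\le CM\log M .
\end{equation}
Extend $W'$ to a white noise using independent randomness, and write $\E'=\E[\,\cdot\mid W']$. Independence has the following consequence:
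\begin{equation}\label{eqn:settled}
\text{if $\zeta$ is within $CM^{-3}$ of a function of $\Theta$, then $|\E'\zeta-\E\zeta|\le2CM^{-3}$.}
\end{equation}

\emph{Constructing a rule.} Let $g'=\E'\check g$ and $\alpha_0=\E'\tau d-\bar d$. The primitive of $\alpha_0$ is $u_0=\E'u-\E u$. At each node, \eqref{eqn:settled} applies to $u-\check g=(u-\tau g)+\tau\E g$, whose mean is $\E u$. Hence $|u_0-g'|\le CM^{-3}$ at all nodes.

At nodes on the top and right edges, \eqref{eqn:settled} applies to $u$ itself, so $|u_0|\le CM^{-3}$ there. The row and column averages of $\alpha_0$ are therefore $O(M^{-2})$, and $\alpha_1=\Pi_M\alpha_0$ is uniformly within $CM^{-2}$ of $\alpha_0$. For large $K$ we thus have $\alpha_1\ge-b$, and also $\E\alpha_1=0$. It follows that
\[
\alpha=b^{-1}\,\E[\alpha_1\mid\Pi_MW']
\]
is a rule of size $M$ for the noise $W'$. Let $\gamma$ be its primitive, and let $u_1$ be the primitive of $\alpha_1$.

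The function $u_1$ is $b$-Lipschitz in each coordinate. By~\eqref{eqn:omega} and~\eqref{eqn:settled},
\[
|g'(x)-g'(\underline x)|\le\E'\big[\tau\omega(x)+\tau(\E\omega)(x)\big]\le C/M .
\]
Together with the bounds at the nodes, this gives
\begin{equation}\label{eqn:close}
\norm{g'-u_1}\le C/M .
\end{equation}

\emph{Comparing values.} Jensen's inequality gives $b^2\E\norm\gamma^2\le\E\norm{u_1}^2$ and $\E\norm{g'}^2\le\E\norm g^2$. Using~\eqref{eqn:apriori} and~\eqref{eqn:close}, we get
\begin{equation}\label{eqn:Ncompare}
b^2M^{-2}N(\alpha)\le\E\norm{u_1}^2+2b^2M^{-2}\le\E\norm g^2+CL^{3/4}K^{-2}.
\end{equation}
Since $b\gamma=\E[u_1\mid\Pi_MW']$, we have $b\,\E W'(\gamma)=\E W'(\Pi_Mu_1)$. Let $\bar u_1$ be the step function of cell averages of $u_1$, and write
\[
\Pi_Mu_1=g'+(\bar u_1-g')+(\Pi_Mu_1-\bar u_1).
\]
We consider the three terms in turn.
\begin{itemize}
\item We have $\E W'(g')=\E W'(\check g)$. By~\eqref{eqn:apriori}, \eqref{eqn:transport} and the Cauchy--Schwarz inequality, this is at least $\E W(g)-CK^{-1/2}L^{7/8}$.
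\item We have $\norm{\bar u_1-g'}\le C/M$ and $\vnorm{\bar u_1-g'}\le C$. Applying~\eqref{eqn:mult} with $KL^{1/4}$ in place of $K$ gives $\E|W'(\bar u_1-g')|\le CK^{-1/2}L^{7/8}$.
\item The last term is an additive step function, so it lies in a fixed space of dimension less than $2M$. Its norm is at most $\norm{u_1}$. Its contribution is at most $(2M\,\E\norm{u_1}^2)^{1/2}\le CK^{-1/2}L^{1/2}$.
\end{itemize}
Therefore $bM^{-1/2}S(\alpha)\ge\E W(g)-CK^{-1/2}L^{7/8}$. Combined with~\eqref{eqn:Ncompare}, this yields
\[
\E\Big[K^{-3/2}W(g)-\tfrac12\norm g^2\Big]\le K^{-3/2}bS(\alpha)M^{-1/2}-\tfrac12b^2N(\alpha)M^{-2}+CL^{7/8}K^{-2}.
\]
If $S(\alpha)\le0$ we are done. Otherwise we use the identity
\[
\max_{t>0}\Big\{y\sqrt t-\tfrac12zt^2\Big\}=\tfrac32\left(\frac{y^4}{16z}\right)^{1/3}\qquad(y,z>0),
\]
and compare with the value at $t=1/M$. The first two terms on the right sum to at most $\frac92\kappa(\alpha)b^{2/3}K^{-2}\log M$, which proves the lemma.
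\end{proof}

\subsection{Proof of Theorems~\ref{thm:risk}, \ref{thm:clt} and~\ref{thm:kappa}}

The argument has four steps.
\begin{itemize}
\item {\bf Step 1:} We show that the error has order at most $\eps$, and that a thin boundary layer contributes little to the criterion.
\item {\bf Step 2:} In the interior, we replace the criterion by a Gaussian quadratic one.
\item {\bf Step 3:} We bound its maximum using the debiasing lemma.
\item {\bf Step 4:} We nearly attain this bound using the product lemma.
\end{itemize}

We use common notation for the two models. For $F\in\cF$ write $g=F-F_0$. In the regression model there is a single index $c=11$, and we set
\[
g_c=g,\qquad \pi_c=1,\qquad m_c(u)=Zu-u^2/2,\qquad \xi=Z .
\]
In the current status model there are four indices, and we set
\[
g_c=p^F_c-p^0_c,\qquad \pi_c=p^0_c,\qquad m_c(u)=\Delta_c\log\Big(1+\frac u{\pi_c(X)}\Big),\qquad \xi=\sum_c\frac{\chi_c\Delta_c}{\pi_c(X)},
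\]
where $\chi_{11}=\chi_{00}=1$ and $\chi_{10}=\chi_{01}=-1$. In both models $\E[\xi\mid X]=0$. Let
\[
w_c=q/\pi_c,\qquad w=\sum_cw_c,\qquad a(x)^2=q(x)\,\E[\xi^2\mid X=x].
\]
Then $a^2/w^2=\sigma^2/q$, so $s^2=\kappa(f_0a^2/w^2)^{2/3}$. The function $s$ is bounded.

Let $\PP_n$ be the empirical measure. For a subset $B$ of the square define
\[
\M^B_n(F)=\sum_c\PP_n\big[m_c(g_c(X))\one_B(X)\big],\qquad \cD_B(F)=\sum_c\int_B\frac{g_c^2}{\pi_c+|g_c|}.
\]
We omit $B$ when it is the whole square. The functional $\M^B_n$ is concave and vanishes at $F_0$, and $\Fh$ maximizes $\M_n$. For each fixed $F$,
\begin{equation}\label{eqn:drift}
\E\M^B_n(F)\le-c_0\cD_B(F),\qquad \cD_B(F)\ge\tfrac12\sum_c\int_Bg_c^2 .
\end{equation}
For the likelihood, the first bound follows from $\sum_cg_c=0$ and the inequality $u-\log(1+u)\ge u^2/(2+2|u|)$.

\subsubsection{Step 1: control the boundary}

For an integer $J\ge1$, let $B_J$ be the complement of $[2^{-J},1-2^{-J}]^2$ in the unit square. Up to a null set, $B_1$ is the whole square. Define
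\[
\Psi_J(r)=\sup\Big\{\big|\M^{B_J}_n(F)-\E\M^{B_J}_n(F)\big|:\ F\in\tfrac12(\cF+F_0),\ \cD(F)\le r^2\Big\}.
\]

\begin{lemma}\label{lem:boundary}
For every $p\ge2$, all large $n$, all $J\ge1$ and all $r\ge\eps$,
\[
\big(\E\Psi_J(r)^p\big)^{1/p}\le C_p\Big(2^{-J/6}\eps r+n^{-1/13}r^2\Big).
\]
\end{lemma}

This is proved in Appendix~\ref{app:boundary}. Let $\bar F=(\Fh+F_0)/2$, so that $\M_n(\bar F)\ge0$ by concavity. If $r^2/4<\cD(\bar F)\le r^2$, then~\eqref{eqn:drift} forces $\Psi_1(r)\ge c_0r^2/4$. We always have $\cD\le4$. Summing Markov's inequality over $O(\log n)$ dyadic values of $r$ therefore gives
\[
\PP\big\{\cD(\bar F)>t^2\eps^2\big\}\le C_p\big(t^{-p}+n^{-p/13}\log n\big)\qquad(t\ge1).
\]
Taking $p$ large and integrating, we obtain
\begin{equation}\label{eqn:moments}
\E\,\cD(\bar F)^2\le C\eps^4,\qquad\text{and hence}\qquad \E\norm{\Fh-F_0}^4\le C\eps^4 .
\end{equation}
In the current status model $\cD(\bar F)$ is comparable to the squared Hellinger error of $\Fh$, so this bounds that error as well.

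\subsubsection{Step 2: reduce to a Gaussian problem}

Fix $t\ge1$, $J\ge2$ and $\delta\in(0,\frac12)$. Write $B=B_J$ and $D=[2^{-J},1-2^{-J}]^2$. Partition $D$ into finitely many squares $Q$, on each of which $f_0$, $a$ and every $w_c$ vary by a factor of at most $1+\delta$. Let $f_Q,a_Q,w_{c,Q}$ be their minima on $Q$, and let $w_Q=\sum_cw_{c,Q}$. All these choices stay fixed as $n\to\infty$.

Consider the convex set
\[
\cF_n=\big\{F\in\cF:\ \max_c\norm{g_c}\le t\eps\big\}.
\]
Each $p^F_c$ is monotone in each coordinate, and $p^0_c$ is uniformly continuous. So if $|g_c(x)|>\eta$ for some $x\in D$, then $|g_c|>\eta/2$ on a square with corner $x$ whose size does not depend on $F$ or $n$. It follows that
\begin{equation}\label{eqn:sup}
\delta_n:=\sup_{F\in\cF_n}\max_c\sup_D|g_c|\to0 .
\end{equation}
Given independent white noises $W_Q$, define
\[
\cQ(F,F')=\sum_c\int_Dw_c\big(p^F_c-p^{F'}_c\big)^2,\qquad
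\G_n(F)=\sum_Qa_Q\sqrt{\frac{|Q|}n}\,W_Q(g^Q)-\tfrac12\cQ(F,F_0).
\]

\begin{lemma}\label{lem:gaussian}
The noises $W_Q$ can be coupled with the data so that
\[
e_n:=\sup_{F\in\cF_n}\big|\M^D_n(F)-\G_n(F)\big|\le\big(t\delta\,\Xi_n+o_P(1)\big)\eps^2 .
\]
Here $\E\Xi_n\le C_J$, and $C_J$ does not depend on $t$, $\delta$ or the partition.
\end{lemma}

The proof is in Appendix~\ref{app:gaussian}.

\subsubsection{Step 3: bound the maximum}

Let $F\in\cF_n$. On a square $Q$, put $g_*=\sum_c(w_{c,Q}/w_Q)\chi_cg_c$. By Jensen's inequality, $\sum_cw_cg_c^2\ge w_Qg_*^2$ on $Q$.

In the regression model $g_*=g$. In the current status model, $g_*-g$ is a linear combination, with bounded coefficients, of the two marginal errors $g_{11}+g_{10}$ and $g_{11}+g_{01}$. Each of these depends on one coordinate and has norm at most $2t\eps$. Applying~\eqref{eqn:mult1} with $K=n^{1/3}$, we get
\[
n^{-1/2}W_Q(g^Q-g_*^Q)=O_P\big(n^{-2/3}\sqrt{\log n}\big)=o_P(\eps^2),
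\]
uniformly over $\cF_n$.

Let $\bar f_Q=(1+\delta)f_Q$. For rectangles $R\subseteq Q$ we have $g_*[R]=g[R]\ge-\bar f_Q|R|$. Also $g_*[Q]\le4\delta_n$. By~\eqref{eqn:variation}, for large $n$ the function $g_*^Q/(\bar f_Q|Q|)$ belongs to $\mathcal G(V,\delta)$, with a fixed $V\ge2$. Rescaling therefore gives
\begin{equation}\label{eqn:upper}
\sup_{F\in\cF_n}\G_n(F)\le U_n+o_P(\eps^2),
\end{equation}
where
\[
U_n=\sum_Qw_Q\bar f_Q^2|Q|^3\sup_{\phi\in\mathcal G(V,\delta)}\Big\{K_Q^{-3/2}W_Q(\phi)-\tfrac12\norm\phi^2\Big\},\qquad
K_Q=|Q|\left(\frac{nw_Q^2\bar f_Q^2}{a_Q^2}\right)^{1/3}.
\]
Since $\log K_Q\sim\frac13\log n$, Lemma~\ref{lem:debias} yields
\begin{equation}\label{eqn:EU}
\limsup_n\frac{\E U_n}{\eps^2}\le\tfrac32\kappa(1+2\delta)^{2/3}\sum_Q|Q|w_Q\left(\frac{\bar f_Qa_Q^2}{w_Q^2}\right)^{2/3}\le\tfrac32\int_Dws^2+C_J\delta .
\end{equation}

\subsubsection{Step 4: construct a near-maximizer}

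Choose a rule $\alpha$ with $\kappa(\alpha)\ge(1-\delta)\kappa$, and let $M,S,N$ be its parameters. For each $Q$ set
\[
v_Q=\left(\frac{a_QS}{2\sqrt n\,w_Qf_QN}\right)^{2/3},\qquad s_Q^2=\kappa(\alpha)\left(\frac{f_Qa_Q^2}{w_Q^2}\right)^{2/3}.
\]
Let $k=k_Q$ be the largest integer with $v_QM^k\le1/\log n$. Then $k\log M\sim\frac13\log n$, and so
\begin{equation}\label{eqn:scale}
f_Q^2v_Q^2kN\sim s_Q^2\eps^2 .
\end{equation}
Pack $Q$ with disjoint squares $R$ of area $v_QM^k$, covering all but a vanishing part of it. On each $R$, build $\Gamma_k$ from the corresponding part of $W_Q$, and set
\[
\gt^{\,R}=f_Q|R|\,\Gamma_k=f_Qv_Q\sqrt{kN}\,V_k .
\]
Set $\gt=0$ elsewhere, and let $\Ft=F_0+\gt$.

By Lemma~\ref{lem:product}(a), $\gt$ vanishes on the boundary of each $R$, and its mixed derivative on $R$ is at least $-f_Q\ge-f_0$. Hence $\Ft$ is a distribution function with the same marginals as $F_0$. In particular $p^{\Ft}_c-p^0_c=\chi_c\gt$ and $\M^B_n(\Ft)=0$.

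Write $\tilde s=\sum_Qs_Q\one_Q$. Lemma~\ref{lem:product} and~\eqref{eqn:scale} give
\begin{equation}\label{eqn:competitor}
\E\gt=0,\qquad \frac{\norm{\gt}^2}{\eps^2}\to\norm{\tilde s}^2\ \text{ in }L^1(\PP),\qquad \E e^{i\theta\gt(x)/\eps}\to e^{-\theta^2\tilde s(x)^2/2}\ \text{ in }L^1(dx).
\end{equation}
For the middle statement we use the weak law of large numbers. The contributions of the squares $R\subseteq Q$ are i.i.d., their number tends to infinity, and after normalization they are uniformly integrable.

By Lemma~\ref{lem:product}(b), a square $R\subseteq Q$ contributes to the linear part of $\G_n(\Ft)$ an expected amount
\[
a_Qn^{-1/2}f_Q|R|^{3/2}kSM^{-k/2}=2|R|\,w_Qf_Q^2v_Q^2kN .
\]
The quadratic part is $-\frac12\int_Dw\gt^2$, and $w_Q\le w\le(1+\delta)w_Q$ on $Q$. Therefore
\[
\liminf_n\eps^{-2}\,\E\G_n(\Ft)\ge\tfrac32\int_Dws^2-C_J\delta .
\]
Moreover, $\gt^{\,Q}/(\bar f_Q|Q|)$ always lies in $\mathcal G(V,\delta)$, so $\G_n(\Ft)\le U_n$. Comparing with~\eqref{eqn:EU}, we conclude that
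\begin{equation}\label{eqn:gap}
U_n-\G_n(\Ft)\ge0,\qquad \limsup_n\eps^{-2}\,\E\big[U_n-\G_n(\Ft)\big]\le C_J\delta .
\end{equation}

\subsubsection{Combining the steps}

Consider the event that $\cD(\bar F)\le t^2\eps^2/8$ and $\norm\gt\le t\eps$. By~\eqref{eqn:moments} and~\eqref{eqn:competitor}, for large $n$ it has probability at least $1-C/t^2$, where $C$ does not depend on $t,J,\delta$. On this event $\Fh$, $\Ft$ and their midpoint all lie in $\cF_n$.

Concavity and~\eqref{eqn:drift} give
\[
\M^B_n(\Fh)\le2\M^B_n(\bar F)\le2\Psi_J(t\eps)-c_0\int_B(\Fh-\Ft)^2,
\]
since $\Ft=F_0$ on $B$. The parallelogram identity and~\eqref{eqn:upper} give
\begin{align*}
\G_n(\Fh)-\G_n(\Ft)&=2\Big[\G_n\big(\tfrac12(\Fh+\Ft)\big)-\G_n(\Ft)\Big]-\tfrac14\cQ(\Fh,\Ft)\\
&\le2\big[U_n-\G_n(\Ft)\big]+o_P(\eps^2)-c_0\int_D(\Fh-\Ft)^2 .
\end{align*}
Here $c_0$ does not depend on $J$, because $w_{11}\ge\min q$. Finally, $\M_n(\Fh)\ge\M_n(\Ft)=\M^D_n(\Ft)$. Adding the two bounds and applying Lemma~\ref{lem:gaussian}, we get
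\[
c_0\norm{\Fh-\Ft}^2\le2\Psi_J(t\eps)+2e_n+2\big[U_n-\G_n(\Ft)\big]+o_P(\eps^2).
\]
By Lemmas~\ref{lem:boundary} and~\ref{lem:gaussian} and by~\eqref{eqn:gap}, the right side is at most $o_P(\eps^2)$ plus a nonnegative variable with mean at most $\big(Ct2^{-J/6}+C_Jt\delta+o(1)\big)\eps^2$.

Given $\eta\in(0,1)$, choose $t$ large, then $J$ large, then $\delta$ small. In this way we can ensure that $\norm{\tilde s-s}\le\eta$ and
\[
\limsup_n\PP\big\{\norm{\Fh-\Ft}^2>\eta\eps^2\big\}\le\eta .
\]
The contribution of this exceptional event to the expectation is controlled by~\eqref{eqn:moments} and the middle statement of~\eqref{eqn:competitor}. Hence
\begin{equation}\label{eqn:final}
\limsup_n\eps^{-2}\,\E\norm{\Fh-\Ft}^2\le C\sqrt\eta .
\end{equation}

Since $\eta$ is arbitrary, \eqref{eqn:competitor} and~\eqref{eqn:final} prove Theorem~\ref{thm:risk}, with the constant claimed in Theorem~\ref{thm:kappa}. They also show that for each $\theta$,
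\[
\E e^{i\theta(\Fh(x)-F_0(x))/\eps}\to e^{-\theta^2s(x)^2/2}\quad\text{in }L^1(dx).
\]
Every subsequence therefore has a further subsequence along which this convergence holds for almost all $(x,\theta)$. Almost everywhere convergence of characteristic functions to a characteristic function implies weak convergence. So along this subsequence the integrand in Theorem~\ref{thm:clt} tends to zero for almost every $x$. Dominated convergence completes the proof.\qed

\section{Discussion}

Least squares and maximum likelihood estimators of a bivariate distribution function resemble univariate isotonic regression in having negligible bias. They differ from it in their rate, which is $n^{-1/3}\sqrt{\log n}$, and in their limit law, which is normal.

Three questions are left open. First, we expect Theorem~\ref{thm:clt} to hold at every interior point, but our comparison is in $L^2$ and cannot exclude exceptional points. Second, we obtain no rate for the bias beyond $o(\eps)$. A polynomial improvement, like that of \citet{dai2020} in one dimension, would allow the number of subsamples in the averaged estimator to grow as a power of $n$. Third, we do not know whether $\kappa$ has a closed form.

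Lemmas~\ref{lem:product} and~\ref{lem:debias} do not depend on the sampling model, so they may also apply to the bivariate Grenander-type density estimator of \citet{pavlides2012}. The product construction itself is planar, since it uses the linear ordering of aspect ratios. In higher dimensions, the order of the associated small ball probability has recently been determined by \citet{bilyk2026}.

\appendix
\section{Additional proofs}

\subsection{Proof of Lemma~\ref{lem:multiplier}}\label{app:multiplier}

Group the Haar functions into \emph{shapes}, each consisting of the translates of one function. There are at most $4(j+1)$ shapes of level $j$, and each contains $2^j$ functions with disjoint supports. If $h$ has level $j$, its coefficient in $g$ is $\beta_h=2^j\int gh$. A quadrant indicator has at most one nonzero coefficient in each shape, and this coefficient has modulus at most $1$. Therefore
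\begin{equation}\label{eqn:haar}
\sum_{h\text{ in one shape}}|\beta_h|\le\vnorm g,\qquad \sum_h2^{-j(h)}\beta_h^2=\norm g^2 .
\end{equation}

In case (ii), we first replace $g$ by its cell averages on a dyadic grid with mesh between $1/(4\nu)$ and $1/(2\nu)$. This changes a quadrant indicator only on one row and one column. So $\Z(g)$ changes by at most
\[
2\nu^{-1/2}\vnorm g\max_B\sum_i|\xi_i|\one_B(X_i),
\]
where $B$ ranges over the rows and columns. Each sum has a bounded exponential moment, so the maximum has $L^p$ norm $O(\log\nu)$. This error is absorbed in each of the three claimed bounds. Only levels $j\le C\log\nu$ now remain.

Put $u_j=2^{-j/2}+\nu^{-1/2}$. In case (i), all terms involving $\nu$ are omitted, here and below. Bernstein's inequality gives
\begin{equation}\label{eqn:bernstein}
\PP\{|\Z(h)|>C_1tu_j\}\le3e^{-t}\qquad(t\ge0)
\end{equation}
for $h$ of level $j$. The maximum of $|\Z(h)|$ over a shape thus has $L^p$ norm at most $C_p(j+1)u_j$. Summing over the shapes with $2^j>K^{9/8}$ and using~\eqref{eqn:haar} proves~\eqref{eqn:tail}. It also shows that, almost surely, the series for $W(g)$ converges uniformly over $\vnorm g\le1$.

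For~\eqref{eqn:mult}, fix $p\ge2$. Let $j_0=\lceil\log_2K\rceil$ and $t_j=C_1p(j-j_0)_+u_j$. By~\eqref{eqn:haar} and the Cauchy--Schwarz inequality,
\[
\sum_h|\beta_h\Z(h)|\le\vnorm g\sum_j4(j+1)t_j+\norm g\left(\sum_h2^{j(h)}\big(|\Z(h)|-t_{j(h)}\big)_+^2\right)^{1/2}.
\]
The first sum is at most $C_p\big(j_0K^{-1/2}+\nu^{-1/2}\log^3\nu\big)\le C_pK^{-1/2}\log K$. By~\eqref{eqn:bernstein} and Minkowski's inequality, the sum inside the square root has $L^{p/2}$ norm at most
\[
C_p\sum_j(j+1)4^ju_j^2e^{-2(j-j_0)_+}\le C_pK\log K .
\]
So the smallest $\Xi$ for which~\eqref{eqn:mult} holds has bounded $L^p$ norm, for every $p$. For functions of one coordinate there are at most two shapes of each level, and the same calculation gives~\eqref{eqn:mult1}.\qed

\subsection{Proof of Lemma~\ref{lem:boundary}}\label{app:boundary}

Partition $(0,1)$ into the intervals $[2^{-i-1},2^{-i}]$, $i\ge1$, and their reflections about $\frac12$. Up to a null set, their products $R$ partition the square, and $B_J$ is a union of such rectangles. We have
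\[
\sum_{R\subseteq B_J}|R|^{1/6}\le C2^{-J/6}.
\]
We bound the contribution of each index $c$ and each rectangle $R$ separately. Let $\underline\pi=\min_R\pi_c$, $\nu=n|R|\underline\pi$ and $L=\log n$. Positivity of $f_0$ gives $\underline\pi\ge c_0|R|$.

Let $R^+$ be the diagonal neighbor of $R$ in the direction in which $p^F_c$ increases. Then $|R^+|\ge|R|/4$, and $\pi_c\le C\underline\pi$ on $R\cup R^+$. In the current status model this last bound follows from a bounded number of applications of~\eqref{eqn:doubling}.

Set $\zeta=|Z|+1$ in the regression model and $\zeta=2\Delta_c$ in the current status model. In both cases,
\begin{equation}\label{eqn:zeta}
\E[\zeta^j\mid X]\le j!\,C^j\underline\pi\qquad\text{for }X\in R,\ j\ge1 .
\end{equation}
If $F\in\frac12(\cF+F_0)$, then $-p^0_c/2\le g_c\le1$. On this range and for $X\in R$, the function $m_c$ is $(\zeta/\underline\pi)$-Lipschitz, and $|m_c|\le\zeta\log(C/|R|)$.

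\emph{Rectangles with $\nu<n^{1/4}$.} By~\eqref{eqn:zeta} and Rosenthal's inequality, $\sum_i\zeta_i\one_R(X_i)$ has $L^p$ norm at most $C_p(\nu+\nu^{1/p})$. The contribution of $R$ thus has $L^p$ norm at most
\[
C_pn^{-1}\big(\nu+\nu^{1/p}\big)\log(C/|R|).
\]
There are $O(L^2)$ rectangles with $|R|\ge1/n$. For the others we use $\nu\le n|R|$ and sum a geometrically decaying series. The total is at most $C_pn^{-3/4}L^3\le C_pn^{-1/13}r^2$.

\emph{Rectangles with $\nu\ge n^{1/4}$.} Suppose $\cD(F)\le r^2$, and put $y=nr^2/\nu$. Monotonicity gives $p^F_c\ge v:=\max_Rp^F_c$ on $R^+$. If $v$ exceeds a large constant multiple of $\underline\pi$, then $g_c\ge v/2\ge\pi_c$ on $R^+$, and so $r^2\ge|R^+|v/4$. In every case, therefore, $v\le C\underline\pi(1+y)$. With~\eqref{eqn:variation} this gives
\[
\vnorm{g_c^R}\le C\underline\pi(1+y),\qquad
\norm{g_c^R}^2\le\frac{r^2}{|R|}\sup_R\big(\pi_c+|g_c|\big)\le C\underline\pi^2y(1+y).
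\]

We now symmetrize and apply the contraction principle \citep[Theorem 4.12]{ledoux1991}. Up to a constant factor, the $L^p$ norm of the contribution of $R$ is at most that of
\[
\frac1{n\underline\pi}\sup_F\Big|\sum_i\epsilon_i\zeta_i\one_R(X_i)g_c(X_i)\Big|,
\]
where the $\epsilon_i$ are independent random signs. By~\eqref{eqn:zeta}, Lemma~\ref{lem:multiplier}(ii) applies on $R$ with the present $\nu$. It bounds this $L^p$ norm by
\[
\frac{C_p}n\Big(\nu^{2/3}\sqrt L\,(\sqrt y+y)+\nu^{1/3}L(1+y)\Big)\le C_p\Big(|R|^{1/6}\eps r+n^{-1/12}Lr^2\Big),
\]
where we used $n^{1/4}\le\nu\le n|R|$ and $r\ge\eps$. There are $O(L^2)$ rectangles in this case. Summing over $R\subseteq B_J$ and over $c$ proves the lemma.\qed

\subsection{Proof of Lemma~\ref{lem:gaussian}}\label{app:gaussian}

All bounds below are uniform over $F\in\cF_n$. We apply Lemma~\ref{lem:multiplier} with $\nu=n$ and $K=n^{1/3}$. Note that the functions $\pi_c$ and $a$ are bounded above and below on $D$.

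\emph{Quadratic expansion.} The remainder $r_c(u)=m_c(u)-m_c'(0)u$ is $C_J\delta_n$-Lipschitz on $|u|\le\delta_n$, with $\delta_n$ as in~\eqref{eqn:sup}. Symmetrization, contraction and~\eqref{eqn:mult} show that $\PP_n[r_c(g_c)\one_D]$ differs from its mean by $O_P(\delta_n\eps^2)$. That mean is $-\frac12(1+O(\delta_n))\int_Dw_cg_c^2$.

In the regression model the linear term is $\xi g$. In the current status model it is
\[
\sum_c\frac{\Delta_c}{\pi_c}g_c=\xi g+\Big(\frac{\Delta_{10}}{\pi_{10}}-\frac{\Delta_{00}}{\pi_{00}}\Big)(g_{11}+g_{10})+\Big(\frac{\Delta_{01}}{\pi_{01}}-\frac{\Delta_{00}}{\pi_{00}}\Big)(g_{11}+g_{01}).
\]
Each of the last two terms is a conditionally centered multiplier times a function of one coordinate. By~\eqref{eqn:mult1} they contribute $o_P(\eps^2)$. Hence in both models
\[
\M^D_n(F)=\PP_n[\xi g\one_D]-\tfrac12\cQ(F,F_0)+o_P(\eps^2).
\]

\emph{Freezing the variance.} For $X\in Q$ write
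\[
\xi=a_Q\frac\xi{a(X)}+\xi\Big(1-\frac{a_Q}{a(X)}\Big).
\]
The second term is conditionally centered and has modulus at most $\delta|\xi|$. Divide it by $\delta$ and apply~\eqref{eqn:mult} once, on the whole of $D$. Its contribution is at most $t\delta\,\Xi_n\eps^2$ with $\E\Xi_n\le C_J$.

\emph{Coupling.} It remains to approximate $\sum_Qa_Q\sqrt{|Q|/n}\,\Z_Q(g^Q)$, where
\[
\Z_Q(g^Q)=\frac1{\sqrt{n|Q|}}\sum_i\frac{\xi_i}{a(X_i)}\,g(X_i)\one_Q(X_i).
\]
These processes have the covariances of independent white noises. Collect their values at all $L^2$-normalized Haar functions with $2^j\le n^{3/8}$ into one vector. This vector has identity covariance and dimension $d_n=O(n^{3/8}\log n)$. It is a sum of $n$ independent centered vectors, whose norms have third moments summing to $\beta_n=O\big(n^{-1/2}(n^{3/8}\log n)^{3/2}\big)$.

Yurinskii's coupling \citep[Chapter 10, Theorem 10]{pollard2002} states that, for any $\ell>0$, such a sum can be coupled to a centered Gaussian vector with the same covariance so that their Euclidean distance exceeds $3\ell$ with probability at most
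\[
Cb_n\Big(1+\frac{|\log b_n|}{d_n}\Big),\qquad b_n=\frac{\beta_nd_n}{\ell^3}.
\]
With $\ell=n^{3/20}$ we have $b_n=O\big(n^{-1/80}(\log n)^{5/2}\big)\to0$. Use the Gaussian vector for the corresponding Haar coefficients of the $W_Q$, and choose their remaining coefficients independently.

By the Cauchy--Schwarz inequality, the coupled levels contribute an error $O_P(n^{-1/2}n^{3/20}\eps)$. By~\eqref{eqn:tail}, the remaining parts of both $\Z_Q$ and $W_Q$ contribute $O_P\big(n^{-11/16}(\log n)^3\big)$. Both errors are $o_P(\eps^2)$, which proves the lemma.\qed

\end{document}
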